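# The worst-case convergence rate of fictitious play

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fictitious play has duality gap $O(t^{-1/\min(m,n)})$ in every $m\times n$ zero-sum game, under any tie-breaking. This improves the Robinson–Shapiro bound $O(t^{-1/(m+n-2)})$ and exactly matches the lower bound of Daskalakis and Pan. The exponent is controlled by a rank, and the bound extends to vanishingly smooth fictitious play. We also construct games with $7k-8$ actions in which the gap is $\Theta(t^{-1/k})$ and no tie occurs after the first round. This answers a question of Abernethy, Lazarsfeld and Wibisono.

## 1. Introduction

Let $A\in\mathbb R^{m\times n}$. In rounds $t=0,1,\dots$ the players choose $x_t\in\Delta_m$ and $y_t\in\Delta_n$. Put $X_t=\sum_{s<t}x_s$, $Y_t=\sum_{s<t}y_s$, and
$$\mathrm{gap}_t=\frac1t\Big(\max_i (AY_t)_i-\min_j (A^\top X_t)_j\Big).$$
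In *fictitious play* (FP) [5], the players choose pure actions $i_t\in\arg\max AY_t$ and $j_t\in\arg\min A^\top X_t$. As usual in this subject, constants may depend on $A$.

### Previous results

Robinson [11] proved that $\mathrm{gap}_t\to0$, and Shapiro [12] extracted the rate $O(t^{-1/(m+n-2)})$ from her proof. This has remained the best general upper bound; see [2, 6]. For square games it is sometimes loosely quoted as $t^{-1/n}$, but the proved exponent is $1/(2n-2)$.

Karlin [8] conjectured the rate $O(t^{-1/2})$. It holds for diagonal matrices with lexicographic tie-breaking [1], and for symmetric play in generalized rock–paper–scissors [9]. Daskalakis and Pan disproved it in general.

> **Theorem** ([6, Theorem 2]). For every $k\ge2$ there is a run of FP on the $k\times k$ identity matrix with $\mathrm{gap}_t=\Theta(t^{-1/k})$ along an infinite sequence of times.

Their runs break ties adversarially. Wang [13] obtained the rate $t^{-1/3}$ with no ties after the first round. Abernethy, Lazarsfeld and Wibisono [2] obtained $t^{-1/k}$ without ties using $(k+1)^2-O(1)$ actions, which is the rate $t^{-\Theta(1/\sqrt n)}$. They ask whether $t^{-\Theta(1/n)}$ is possible under fixed tie-breaking.

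### New results

Let $r=r(A)$ be the rank of the matrix $(A_{ij}-A_{in}-A_{mj}+A_{mn})_{i<m,\,j<n}$. Equivalently, $r$ is the rank of $A$ as a bilinear form on vectors with zero sum. Thus
$$r\le \min(m,n)-1\qquad\text{and}\qquad r\le\operatorname{rank}A.$$

**Theorem 1.** Fix $A$ and $\Delta\ge0$. Suppose that in every round the players choose pure actions with
$$(AY_t)_{i_t}\ge\max AY_t-\Delta,\qquad (A^\top X_t)_{j_t}\le\min A^\top X_t+\Delta .$$
Then for all $t\ge1$,
$$\mathrm{gap}_t\le C\,t^{-1/(r+1)}\le C\,t^{-1/\min(m,n)},\qquad C=C(A,\Delta).$$

The case $\Delta=0$ is FP with arbitrary tie-breaking. Positive $\Delta$ covers priors, alternating updates and bounded delays.

The exponent $1/(r+1)$ is optimal for all $m,n$ and all $1\le r<\min(m,n)$. To see this, duplicate rows and columns of the $(r+1)\times(r+1)$ identity matrix and use the run of [6]. Hence, for $m,n\ge2$, **the worst-case exponent of FP is exactly $1/\min(m,n)$**. In particular, Karlin's conjecture holds for all $m\times n$ games and all tie-breaking if and only if $\min(m,n)\le2$.

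The second result concerns the vanishingly smooth fictitious play of Benaïm and Faure [4], in the version where mixed actions are observed. Let $f_1,f_2$ be continuous strongly convex functions on $\Delta_m,\Delta_n$ with minimum $0$, and put $R=\max f_1+\max f_2$. Let $x_0,y_0$ be arbitrary, and for $t\ge1$ let
$$x_t=\arg\max_x\Big\{\frac{x^\top AY_t}{t}-\frac{f_1(x)}{\beta_t}\Big\},\qquad 
y_t=\arg\min_y\Big\{\frac{X_t^\top Ay}{t}+\frac{f_2(y)}{\beta_t}\Big\}.$$

**Theorem 2.** Suppose $0<\beta_t\le\beta_{t+1}\le(1+\kappa/t)\beta_t$, and put $\delta_t=t/\beta_t$. Then
$$t\cdot\mathrm{gap}_t\le C\,t^{r/(r+1)}+R\Big(\delta_t+\sum_{s=1}^{t-1}(\delta_s-\delta_{s+1})_+\Big),$$
where $C$ depends only on $A,f_1,f_2,\kappa$. In particular, $\beta_t=ct^\nu$ gives $\mathrm{gap}_t=O(t^{-\min(\nu,\,1/(r+1))})$ for every $\nu>0$.

Against an arbitrary opponent, consistency holds for $\nu<1$ and can fail at $\nu=1$ [4]. The case $\nu=1$ is follow-the-regularized-leader with a constant step size, and includes multiplicative weights. There Theorem 2 gives each player regret $O(t^{r/(r+1)})$ in every zero-sum game. Earlier, regret $O(\sqrt t)$ was proved for constant-step gradient descent in $2\times2$ games [3] and in symmetric rock–paper–scissors with large steps [9]. Convergence without a rate follows from [10].

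**Theorem 3.** For every $k\ge3$ there is a rational skew-symmetric matrix of size $7k-8$ with the following property. If both players start with the first action, then every later best response in FP is unique, and $\mathrm{gap}_t=\Theta(t^{-1/k})$.

Pad these games with actions that are never played. It follows that, under lexicographic tie-breaking, the worst-case exponent for $n\times n$ games lies between $1/n$ and $7/(n+2)$ for all $n\ge13$. This answers the question of [2] affirmatively.

We do not close this factor of $7$. Also, our constant $C$ depends on the conditioning of $A$, whereas Shapiro's depends only on $m$, $n$ and $\max|A_{ij}|$.

### Method

The proof of Theorem 2 uses the Lyapunov function of Benaïm and Faure [4]. They treat the process as a non-autonomous system, estimate a time-dependent smoothed Lyapunov function on windows of varying length, and chain the estimates. Both upper bounds also chain estimates over windows, using Robinson's induction over subgames.

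Robinson's induction loses in the exponent at every action. We show that every subgame has either a *clock* or a family of *conservation laws*. A subgame with a clock is non-autonomous, and geometrically shrinking windows handle it with no loss. With conservation laws, a loss occurs only when the rank of a skew-symmetric form drops, and that rank drops in steps of two.

Theorem 3 is a separate construction, given in Section 6.

## 2. Scores, clocks and conservation laws

Let $V$ be a finite set and $S$ a skew-symmetric $V\times V$ matrix. Write $\|S\|=\max|S_{uv}|$ and $\omega(p,q)=p^\top Sq$. A *trajectory* is a sequence
$$z_{t+1}=z_t+Sp_t,\qquad p_t\in\Delta(V),$$
with an arbitrary initial score vector. Its *height* is $H_t=\max_v z_t(v)$. The *slack* of $v$ is $s_t(v)=H_t-z_t(v)\ge0$.

For nonempty $B\subseteq V$, let $W_B$ be the space of vectors supported on $B$ with zero sum. The rank of $\omega$ on $W_B$ is even; call it $2\rho(B)$. Clearly $\rho$ is monotone under inclusion. If $\rho(B)=0$ and $o\in B$, expanding $\omega(e_u-e_o,e_v-e_o)=0$ gives
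$$S_{uv}=c_u-c_v\quad(u,v\in B),\qquad\text{where } c_u=S_{uo}.\tag{1}$$

For a game $A$, take
$$V=[m]\times[n],\qquad S_{(i,j),(k,l)}=A_{il}-A_{kj},\qquad p_t=x_t\otimes y_t,\qquad z_0=0.$$
Then $z_t(i,j)=(AY_t)_i-(A^\top X_t)_j$. If $w,w'\in W_V$ have marginals $(\xi,\eta)$ and $(\xi',\eta')$, then $\omega(w,w')=\xi^\top A\eta'-\xi'^\top A\eta$. Every pair of zero-sum vectors occurs as a pair of marginals. Hence
$$H_t=t\cdot \mathrm{gap}_t,\qquad \rho(V)=r(A).\tag{2}$$

**Lemma 4.** For every nonempty $B\subseteq V$, one of the following holds.

- **(a) Clock.** There is $\theta\in W_B$ with $\omega(\theta,e_v)=1$ for all $v\in B$.
- **(b) Conservation laws.** For every nonempty $D\subseteq B$ with $\rho(D)=\rho(B)$, there is a vector $\lambda_D$, supported on $D$ and with sum $1$, such that $\omega(\lambda_D,e_v)=0$ for all $v\in B$.

The vectors $\lambda_D$ may have negative entries.

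*Proof.* Let $Z=\{\theta\in W_B:\omega(\theta,W_B)=0\}$. For $\theta\in Z$, the number $\omega(\theta,e_v)$ is the same for all $v\in B$. If it is nonzero for some $\theta\in Z$, rescaling gives (a).

Suppose it always vanishes, and let $D$ be as in (b). Choose a subspace $U\subseteq W_D$ of dimension $2\rho(B)$ on which $\omega$ is nondegenerate. Then $U\cap Z=0$, and counting dimensions gives $W_B=U\oplus Z$.

Fix $o\in D$. By nondegeneracy there is $u\in U$ such that $\lambda_D=e_o+u$ is $\omega$-orthogonal to $U$. This vector is also orthogonal to $Z$, by assumption, and to itself. Since $U$, $Z$ and $\lambda_D$ span $\mathbb R^B$, (b) follows. ∎

## 3. The window estimate

In Sections 3–5 we rescale so that $\|S\|\le1$.

A *window* is an integer interval $I=[a,b]$ of length $|I|=b-a\ge1$. Its *active set* is
$$\operatorname{act}(I)=\{v:\ s_t(v)\le|I|\text{ for some }t\in I\}.$$
This set is nonempty, and $J\subseteq I$ implies $\operatorname{act}(J)\subseteq\operatorname{act}(I)$. Slacks change by at most $2$ per step, so
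$$s_t(v)\le3|I|\qquad(v\in\operatorname{act}(I),\ t\in I).\tag{3}$$

Given a real sequence $\Lambda_t$, which will be our Lyapunov function, write $G([a,b])=\Lambda_b-\Lambda_a$.

**Proposition 5.** Let $\delta,K\ge1$. Suppose that, on some time interval, a trajectory and a sequence $\Lambda_t$ satisfy:

- **(H1)** $\langle p_t,s_t\rangle\le\delta$ for all $t$;
- **(H2)** $G([a,b])\le H_b-H_a+\delta$ for every window $[a,b]$;
- **(H3)** $\Lambda_{t+1}-\Lambda_t\le K/\delta$ at every step;
- **(H4)** $G(I)\le K$ whenever $\rho(\operatorname{act}(I))=0$.

Then every window in that interval satisfies
$$G(I)\le C\,|I|^{\rho(V)/(\rho(V)+1)}.$$
The constant $C$ depends only on $S$ and $K$. In particular, it does not depend on $\delta$ or on the initial scores.

*Proof.* By (H1) and the definition of the active set,
$$p_t\big(V\setminus\operatorname{act}(I)\big)\le\delta/|I|\qquad(t\in I).\tag{4}$$
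Suppose that a vector $w$ satisfies $\omega(w,e_v)=c$ for all $v\in\operatorname{act}(I)$. Then $|c|\le\|w\|_1$, and (4) gives
$$\big|\langle w,z_{t'}-z_t\rangle-c\,(t'-t)\big|\le2\|w\|_1\delta\qquad(t,t'\in I).\tag{5}$$

We prove by induction on $|B|$ that there is $C_B=C_B(S,K)$ with
$$G(I)\le C_B|I|^{\rho(B)/(\rho(B)+1)}\qquad\text{whenever }\operatorname{act}(I)\subseteq B.\tag{6}$$
If $\rho(B)=0$, this is (H4). So let $\rho=\rho(B)\ge1$ and $\alpha=\rho/(\rho+1)\ge\frac12$. Let $C'$ be the largest of the constants for proper subsets of $B$, and put $T=|I|$.

If $\operatorname{act}(I)\ne B$, then $G(I)\le C'T^\alpha$ by induction. If $T\le\delta^2$, then (H3) gives $G(I)\le KT/\delta\le KT^\alpha$. Taking $C_B\ge\max(C',K)$, we may therefore assume
$$\operatorname{act}(I)=B,\qquad \delta<\sqrt T.$$

Below, *cutting $I$ at scale $L$* means dividing it into consecutive pieces of length $L$, the last possibly shorter. We treat the two cases of Lemma 4.

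**Case (a): $B$ has a clock $\theta$.** Let $N=\|\theta\|_1\ge1$. We use a second induction, on $T$. If $T<64N^2$, then $G(I)\le KT\le8NKT^\alpha$.

Otherwise cut $I$ at scale $L=\lfloor T/(24N)\rfloor\ge T/(48N)$. There are at most $49N$ pieces. Those whose active set is not $B$ contribute at most $49NC'T^\alpha$ in total, and the same bound holds for any subcollection of them.

If some piece has active set $B$, let $I'=[t,t']$ run from the start of the first such piece to the end of the last. Since $\theta$ has zero sum, $\langle\theta,z_t\rangle=-\langle\theta,s_t\rangle$. By (3) this has absolute value at most $3NL$, and likewise at $t'$. Now (5) gives
$$|I'|\le6NL+2N\delta\le T/4+T/4=T/2.$$
By the induction on $T$,
$$G(I)\le C_B(T/2)^\alpha+49NC'T^\alpha .$$
So (6) holds as soon as $C_B\ge\max\{8NK,\ 49NC'/(1-2^{-\alpha})\}$.

**Case (b): $B$ has conservation laws.** Cut $I$ at scale $L=\lceil T^\alpha\rceil$. Then $\delta\le L\le T$, and there are at most $2T/L$ pieces. Call a piece *full* if its active set $D$ has $\rho(D)=\rho$. By the induction on $|B|$, a piece that is not full contributes at most $C'L^{1-1/\rho}$.

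Suppose that $[t,t']$ begins and ends with full pieces having the same active set $D$. The two pieces may coincide. Since $\lambda_D$ has sum $1$,
$$H_t=\langle\lambda_D,z_t\rangle+\langle\lambda_D,s_t\rangle,$$
and likewise at $t'$. Thus (H2), (5) and (3) give
$$G([t,t'])\le\delta+2\|\lambda_D\|_1\delta+6\|\lambda_D\|_1L\le9\|\lambda_D\|_1L.\tag{7}$$

Scan the pieces from left to right. On meeting a full piece, merge it with everything up to and including the last piece that has the same active set. Continue after the merged block. Each set $D$ is used at most once, and the unmerged pieces are not full. Therefore
$$G(I)\le9L\sum_D\|\lambda_D\|_1+2C'\,TL^{-1/\rho}.$$
Finally, $L\le2T^\alpha$ and $TL^{-1/\rho}\le T^{1-1/(\rho+1)}=T^\alpha$. This proves (6). ∎

## 4. Proof of Theorem 1

**Proposition 6.** Let $\delta\ge1$. If a trajectory has $p_t=e_{a_t}$ with $s_t(a_t)\le\delta$ for all $t$, then
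$$H_t-H_0\le C(S,\delta)\,t^{\rho(V)/(\rho(V)+1)}.$$

*Proof.* Apply Proposition 5 with $\Lambda=H$ and $K=|V|^2(\delta+2)$. Conditions (H1)–(H3) are immediate.

For (H4), let $B=\operatorname{act}(I)$ have $\rho(B)=0$. If $|I|\le\delta$, then $G(I)\le\delta$. Otherwise every action played in $I$ belongs to $B$. For each step $t\to t+1$ in $I$, choose a maximizer $u_t$ of $z_{t+1}$. Then $u_t\in B$ and
$$H_{t+1}-H_t\le S_{u_ta_t}.$$

Fix $u,v\in B$ with $S_{uv}>0$. By (1), the difference $z_t(u)-z_t(v)$ increases by exactly $S_{uv}$ at every step in $I$. When $(u_t,a_t)=(u,v)$, this difference lies in $[-1,\delta]$. So this happens at most $1+(\delta+1)/S_{uv}$ times, and these steps contribute at most $\delta+2$ in total. Summing over pairs $(u,v)$ proves (H4). ∎

Under the hypothesis of Theorem 1, the pair $(i_t,j_t)$ has slack at most $2\Delta$. After rescaling, Theorem 1 follows from Proposition 6 and (2). ∎

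We record two further consequences.

*Symmetric play.* Suppose $A$ is skew-symmetric of size $n$ and both players choose the same best response. Apply Proposition 6 with $S=A$. Since $2\rho(V)\le n-1$, we get $\mathrm{gap}_t=O(t^{-1/\lceil n/2\rceil})$.

*Small supports.* Suppose the equilibrium is unique and the smaller of its two supports has size $k$. By strict complementarity [7], the best responses to the equilibrium are exactly the actions in its supports. The empirical strategies converge to the equilibrium, so eventually all best responses lie in these supports. Proposition 6, applied to that subgame, gives $\mathrm{gap}_t=O(t^{-1/k})$.

## 5. Proof of Theorem 2

The next lemma shows that Lipschitz continuity of the smooth response compensates for the mass it places outside the active set.

**Lemma 7.** Suppose that (H1) holds and that, at every step,
$$\Lambda_{t+1}-\Lambda_t\le\omega(p_{t+1},p_t),\qquad \|p_{t+1}-p_t\|_1\le K_0/\delta.\tag{8}$$
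Then (H3) and (H4) hold with $K=8+6K_0$.

*Proof.* (H3) follows from $\omega(p_{t+1},p_t)=\omega(p_{t+1}-p_t,p_t)$.

Let $B=\operatorname{act}(I)$ have $\rho(B)=0$. Fix $o\in B$ and put $c_u=S_{uo}$ for all $u\in V$. The matrix $E_{uv}=S_{uv}-c_u+c_v$ is skew-symmetric with $\|E\|\le3$, and by (1) it vanishes on $B\times B$. Define
$$Q_{uv}=\begin{cases}0,&v\in B,\\ E_{uv},&u\in B,\ v\notin B,\\ E_{uv}/2,&u,v\notin B.\end{cases}$$
Then $E=Q-Q^\top$, and (4) gives $\|Qp_t\|_\infty\le3\delta/|I|$ for $t\in I$.

With $q_t=p_t^\top Qp_t$ we have the identity
$$\omega(p_{t+1},p_t)=\langle c,p_{t+1}-p_t\rangle+(q_t-q_{t+1})+(p_{t+1}-p_t)^\top Q(p_t+p_{t+1}).$$
Sum over the steps in $I$. The first two terms telescope to at most $2+6$. The last terms sum to at most $|I|\cdot(K_0/\delta)\cdot(6\delta/|I|)=6K_0$. ∎

*Proof of Theorem 2.* Rescale $A,f_1,f_2$ by a common factor so that $|A_{ij}|\le\frac12$. This does not change the play. Following [4], use the time-dependent smoothed height
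$$\Phi_t=\max_{x,y}\big\{\langle x\otimes y,z_t\rangle-\delta_t(f_1(x)+f_2(y))\big\}.$$
The maximum is attained at $(x_t,y_t)$. Therefore
$$H_t-R\delta_t\le\Phi_t\le\langle p_t,z_t\rangle\le H_t.\tag{9}$$
Testing $\Phi_t$ at $(x_{t+1},y_{t+1})$ gives
$$\Phi_{t+1}-\Phi_t\le\omega(p_{t+1},p_t)+R(\delta_t-\delta_{t+1})_+ .$$
So the first inequality of (8) holds for
$$\Lambda_t=\Phi_t-R\sum_{s=1}^{t-1}(\delta_s-\delta_{s+1})_+.$$

Work on an interval $[T,2T]$ and put $\delta=\max(1,\,2RT/\beta_T)$. On this interval $R\delta_t\le\delta$, so (9) gives (H1) and (H2).

Let both $f_i$ be $\mu$-strongly convex for $\|\cdot\|_1$. Then $U\mapsto\arg\max_x\{\langle x,U\rangle-f_i(x)\}$ is $1/\mu$-Lipschitz from $\ell_\infty$ to $\ell_1$. We have $\beta_t\le e^\kappa\beta_T$ on $[T,2T]$, and
$$\Big\|\beta_{t+1}\frac{AY_{t+1}}{t+1}-\beta_t\frac{AY_t}{t}\Big\|_\infty\le\Big(\frac\kappa2+1\Big)\frac{\beta_t}{t}.$$
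The same estimate holds for the column player. Hence
$$\|p_{t+1}-p_t\|_1\le\min\Big\{2,\ \frac{(\kappa+2)e^\kappa\beta_T}{\mu T}\Big\}\le\frac{K_0}{\delta},
\qquad K_0=\max\Big\{2,\ \frac{2R(\kappa+2)e^\kappa}{\mu}\Big\}.$$

Lemma 7 and Proposition 5 now give $\Lambda_t-\Lambda_T\le CT^{r/(r+1)}$ for $T\le t\le2T$, with $C$ independent of $T$.

If $r\ge1$, summing over dyadic intervals gives $\Lambda_t-\Lambda_1=O(t^{r/(r+1)})$. If $r=0$, the first inequality of (8) telescopes by (1), and $\Lambda_t-\Lambda_1\le2$. Since $\Lambda_1\le1$ and $H_t\le\Phi_t+R\delta_t$, the theorem follows. ∎

*Individual regrets at constant step size.* Let $\beta_t=\eta t$, and let $x_0,y_0$ minimize $f_1,f_2$. Put $\varphi(U)=\max_x\{\langle x,U\rangle-f_1(x)/\eta\}$. Then $\varphi(AY_{s+1})\ge\varphi(AY_s)+x_s^\top Ay_s$, so
$$\sum_{s<t}x_s^\top Ay_s\le\varphi(AY_t)\le\max AY_t.$$
Thus the row player's regret is nonnegative, and by symmetry so is the column player's. The two regrets sum to $t\cdot\mathrm{gap}_t$. Each is therefore at most $Ct^{r/(r+1)}+R/\eta$, with $C$ independent of $\eta$.

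## 6. Proof of Theorem 3

We use three ideas from [13] and [2]: replaying a smaller game at increasing heights, restoring its scores with reset actions played for polynomial lengths of time, and starting with a setup action.

In [2], level $j$ of the recursion needs order $j$ reset actions. Here each level repeats *the same* inner run many times, so its reset is one-dimensional and the level costs only four actions. The parameters of all levels are updated together by one final layer of linear size.

A *run* is a trajectory with pure actions $a_t$. It is *strict* if $a_t$ is always the unique maximizer of $z_t$. Along a strict run the height is nondecreasing, because $S_{aa}=0$, and it rises by at most $\|S\|$ per step.

### 6.1 A test for strictness

**Lemma 8.** Partition the actions into at least two blocks. Consider an infinite run made of nonempty visits to the blocks in a fixed cyclic order, and put $\ell_t=z_t(a_t)$. Suppose:

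1. $\ell_t$ is nondecreasing, and $a_t$ is the unique maximizer within its own block.
2. Immediately after a visit to a block, all its actions have score less than $\ell_t$.
3. For each action $v$, the steps between consecutive visits to its block consist of an initial stretch on which $S_{va_t}\le0$, followed by a final stretch on which $S_{va_t}>\ell_{t+1}-\ell_t$.

Then the run is strict from its second cycle on.

*Proof.* The quantity $\ell_t-z_t(v)$ is positive at the start of the initial stretch and does not decrease along it. Along the final stretch it strictly decreases, reaching a nonnegative value at the start of the next visit. So it is positive at every step between the visits. ∎

### 6.2 Nested loops

A *family of order $d\ge2$* consists of a rational skew-symmetric matrix $S$ and a finite strict run for each integer $q\ge1$. Denote the initial scores of this run by $z(q)$, its vector of action counts by $\nu(q)$, its length by $\tau(q)$, and its final height by $h(q)$. We require:

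- **(F1)** All of these are polynomials in $q$ with rational coefficients. Also $\max z(q)=0$ for $q\ge1$, $\nu(0)=0$ and $h(0)=0$.
- **(F2)** $\deg\tau=d$, $\deg h=d-1$, and $\deg z\le d-1$.
- **(F3)** $S\nu(q)=h(q)\,w$ for a fixed rational vector $w$.
- **(F4)** The last step of every run plays the same action and raises the height by the same amount $c>0$.

Since $\nu^\top S\nu=0$ and $h(q)>0$, (F3) implies $\langle w,\nu(q)\rangle=0$.

**Lemma 9.** For every $d\ge2$ there is a family of order $d$ with $4d-5$ actions.

*Proof.* For $d=2$, take three actions with $S_{21}=S_{32}=S_{13}=3$. In cycle $i=0,\dots,q-1$, play actions $1,2,3$ for $3i+1$, $3i+2$, $3i+3$ steps respectively. The scores pass through
$$(3i,\,-6i-2,\,3i-1)\to(3i,\,3i+1,\,-6i-4)\to(-6i-6,\,3i+1,\,3i+2)\to(3i+3,\,-6i-8,\,3i+2).$$
This run is strict, with $h=3q$, $w=(1,-2,1)$ and $c=1$.

Now take a family of order $d$ on a set $V$, and an integer $K>10(\|S\|+\|w\|_\infty)$. After replacing $q$ by a fixed multiple of $q$, we may assume that $\tau=\tau(q)$ is even and $h=h(q)$ is a multiple of $2K$. Add four actions, with the following skew-symmetric matrix:
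$$\begin{array}{c|ccccc}
 &V&u_1&u_2&u_3&u_4\\\hline
V&S&-K\mathbf 1&-\frac K2\mathbf 1-w&0&K\mathbf 1\\
u_1&K\mathbf 1^\top&0&-K&-2K&2K\\
u_2&\frac K2\mathbf 1^\top+w^\top&K&0&-K&0\\
u_3&0&2K&K&0&-2K\\
u_4&-K\mathbf 1^\top&-2K&0&2K&0
\end{array}$$

Put $g=h+2K$ and $\gamma=g/(2K)$. In cycle $i=0,1,\dots$, play the old run with parameter $q$. Then play $u_1,u_2,u_3,u_4$ for $A_i,\ h,\ B_i,\ C_i$ steps respectively, where
$$A_i=(3i+1)\gamma,\qquad B_i=(3i+2)\gamma+\tau/2,\qquad C_i=(3i+3)\gamma+h/2.$$
These are positive integers.

Over cycle $i$, the score of $v\in V$ changes by
$$hw_v-KA_i-(K/2+w_v)h+KC_i=g.$$
Between their visits in cycles $i$ and $i+1$, the scores of the new actions change by
$$\begin{aligned}
u_1:&\quad -Kh-2KB_i+2KC_i+K\tau=g,\\
u_2:&\quad -KB_i+K\tau/2+\langle w,\nu\rangle+KA_{i+1}=g,\\
u_3:&\quad -2KC_i+2KA_{i+1}+Kh=g,\\
u_4:&\quad -K\tau-2KA_{i+1}+2KB_{i+1}=g.
\end{aligned}$$
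We can therefore choose the initial scores so that, in every cycle $i$, the old scores start at $z(q)+ig\mathbf 1$ and $u_j$ is played at score $ig+h+2jK/5$. These initial scores are affine functions of $z(q),\tau,h$.

Apply Lemma 8 to the blocks $V,\{u_1\},\dots,\{u_4\}$. Conditions 1 and 2 hold by the choice of scores. Every increment of $\ell_t$ is at most $\|S\|+2K/5$, and every positive entry between different blocks exceeds this number. Each row, read cyclically starting after its own block, has nonpositive entries followed by positive ones. So condition 3 holds.

The new run with parameter $q$ consists of cycles $1,\dots,q$, with $g$ subtracted from all scores. It is strict, and its final height $qg$ has degree $d$. Its counts are polynomials vanishing at $0$, its length has degree $d+1$, and its initial scores have degree at most $d$. This gives (F1) and (F2).

Over each complete cycle the scores change by
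$$g\cdot\big(\mathbf 1_V,\ 1,\ -\tfrac12,\ -2,\ 1\big),$$
which gives (F3). The last step plays $u_4$ and raises the height by $2K/5$, which gives (F4). ∎

### 6.3 Joining the runs

**Lemma 10.** Given a family of order $d$, one can add $3(d+1)$ actions and obtain a rational skew-symmetric matrix with an infinite strict run, from rational initial scores, such that $H_t=\Theta(t^{d/(d+1)})$.

*Proof.* Delete the last step of each run. The shortened run has counts $\hat\nu(q)$, length $\hat\tau(q)=\tau(q)-1$, and final height $h(q)-c$. Let $h_0,\tau_0>0$ be the leading coefficients of $h,\tau$.

Let $p=3(d+1)$. We add actions $u_1,\dots,u_p$ and use the matrix
$$\begin{pmatrix}S&-E^\top\\E&L-L^\top\end{pmatrix},$$
where $L$ is strictly lower triangular.

Phases are indexed by the large multiples $q$ of a positive integer $\sigma$. Phase $q$ plays the shortened run with parameter $q$, and then plays each $u_j$, in order, for $m_j(q)$ steps. We must choose $\sigma$, $E$, $L$ and the polynomial vector $m(q)$.

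Let $W$ be the polynomial with $W(0)=0$ and $W(q)-W(q-\sigma)=h(q)$. It has degree $d$ and leading coefficient $h_0/(d\sigma)$. We want the following scores, for a small $\eta>0$:
$$\text{in phase }q,\text{ the old scores start at }z(q)+W(q-\sigma)\mathbf 1,\text{ and }u_j\text{ is played at score }W(q)-c+j\eta.\tag{10}$$
Put
$$b(q)=z(q+\sigma)-z(q)+h(q)\mathbf 1-S\hat\nu(q).$$
This has degree at most $d-1$. Property (10) passes from one phase to the next provided that
$$-E^\top m(q)=b(q),\tag{11}$$
$$E\hat\nu(q)+Lm(q)-L^\top m(q-\sigma)=h(q)\mathbf 1.\tag{12}$$

**Step 1: a scalar equation.** Multiplying (12), at $q=y$, by $m(x)^\top$ leads to
$$F(x,y)-F(y-\sigma,x)=\langle b(x),\hat\nu(y)\rangle+M(x)h(y),\tag{13}$$
where $F(x,y)=m(x)^\top Lm(y)$ and $M=\sum_jm_j$. We first solve (13) for polynomials $F,M$ of degree at most $d$ in each variable.

Write $\mathcal TF$ for the left side of (13), and treat $\sigma$ as an indeterminate. Consider the following polynomials, where dots denote terms of lower total degree in $x,y$:
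$$\begin{aligned}
\text{(i)}\quad&\mathcal T(x^iy^j)=x^iy^j-x^jy^i+\cdots&&(0\le i,j\le d,\ i\ne j),\\
\text{(ii)}\quad&\sigma^{-1}\mathcal T(x^iy^j+x^jy^i)=jx^iy^{j-1}+ix^jy^{i-1}+\cdots&&(0\le i,j\le d,\ i+j\ge1),\\
\text{(iii)}\quad&x^ih(y)=h_0x^iy^{d-1}+\cdots&&(1\le i\le d-1).
\end{aligned}$$
They have degree at most $d$ in each variable and coefficients in $\mathbb Q[\sigma]$.

We claim that their leading forms span all monomials of degree at most $d$ in each variable and of total degree $s\le2d-1$. Modulo (i), we may exchange $x$ and $y$ in a monomial. Then (ii) links each monomial of total degree $s$ to the next one, with nonzero coefficients. So it suffices to obtain one monomial for each $s$:

- For $s<d$, use (ii) with $(i,j)=(0,s+1)$.
- For $d\le s\le2d-2$, use (iii).
- For $s=2d-1$, use (ii) with $i=j=d$.

This proves the claim.

The polynomial $\langle b(x),\hat\nu(y)\rangle$ has total degree at most $2d-1$. Eliminating leading terms writes it as a $\mathbb Q[\sigma]$-combination of (i)–(iii). This gives a solution $(F_1,M_1)$ of (13) with
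$$M_1(x)=\sum_{i=1}^{d-1}c_i(\sigma)x^i,\qquad c_i\in\mathbb Q[\sigma].$$
Also $\mathcal T(W(x)W(y))=W(x)h(y)$. So, with $\mu=1/(\|S\|+1)$, another solution is
$$F=F_1+\mu W(x)W(y),\qquad M=M_1+\mu W.$$

Now fix $\sigma$ to be $p$ times a common denominator of all coefficients of the $c_i$ and of $\mu h$. Since $h(0)=0$ and $W(j\sigma)=\sum_{i=1}^jh(i\sigma)$, the number $M(q)/p$ is an integer for every positive multiple $q$ of $\sigma$.

The leading coefficient of $M$ is $M_0=\mu h_0/(d\sigma)>0$. Let $F_0$ be the coefficient of $x^dy^d$ in $F$. Set $x=y=q$ in (13), use $\hat\nu^\top S\hat\nu=0$, and compare coefficients of $q^{2d-1}$. This gives $d\sigma F_0=h_0(\tau_0+M_0)$. Hence $F_0>0$, and
$$\alpha:=\frac{2F_0}{M_0\tau_0}>\frac2\mu=2\|S\|+2.\tag{14}$$

**Step 2: the run lengths.** Let $1/\varepsilon$ be a large integer. Put
$$\psi_a(q)=\varepsilon^{a-d}q^a\quad(0\le a<d),\qquad\psi_d=-\sum_{a<d}\psi_a,\qquad\phi_a=M/p+\psi_a\quad(0\le a\le d).$$
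The entries of $\phi=(\phi_0,\dots,\phi_d)^\top$ sum to $M/3$ and form a basis of the polynomials of degree at most $d$. They are positive integers at all large multiples of $\sigma$. Divide the new actions into three consecutive groups of size $d+1$, and take $m=(\phi,\phi,\phi)$.

Let $[f]$ be the coordinate vector of $f$ in this basis. Then $[M/3]=\mathbf 1$, and $[q^a]=\varepsilon^{d-a}\big(e_a-\frac1{d+1}\mathbf 1\big)$ for $a<d$. The following limits hold as $\varepsilon\to0$, where $J$ is the all-ones matrix.

- For fixed $f$ whose coefficient of $q^d$ is $f_0$, we have $[f]\to(3f_0/M_0)\mathbf 1$.
- Writing $F(x,y)=\phi(x)^\top\Gamma\phi(y)$, we have $\Gamma\to(9F_0/M_0^2)J$.
- Writing $b(q)=N^\top\phi(q)$, we have $N\to0$.
- Writing $\phi(q-\sigma)=D\phi(q)$, we have $D\to I$. Indeed, for $a<d$ the difference $\psi_a(q-\sigma)-\psi_a(q)$ is a combination of $\psi_0,\dots,\psi_{a-1}$ with coefficients $O(\varepsilon)$, and $M(q-\sigma)-M(q)$ is a fixed polynomial of degree less than $d$.

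**Step 3: the matrices.** Let $U$ be the strictly lower triangular matrix of ones of size $d+1$. Set
$$E=\begin{pmatrix}\alpha\mathbf 1\mathbf 1^\top\\0\\-\alpha\mathbf 1\mathbf 1^\top-N\end{pmatrix},\qquad
L=\begin{pmatrix}\varepsilon U&0&0\\L_{21}&\varepsilon U&0\\L_{31}&L_{32}&\varepsilon U\end{pmatrix}.$$
Then (11) holds. Define the remaining blocks by
$$\begin{aligned}
(L_{21}+L_{31})^\top D&=\mathbf 1[\alpha\hat\tau-h]^\top+\varepsilon(U-U^\top D),\\
L_{32}&=\Gamma-3\varepsilon U-(L_{21}+L_{31}),\\
L_{21}&=L_{32}^\top D+\mathbf 1[h]^\top-\varepsilon(U-U^\top D).
\end{aligned}$$
Since $D$ is invertible, these equations determine $L_{21}+L_{31}$, $L_{32}$ and $L_{21}$ in turn. All entries are rational.

The first and third equations are exactly (12) for the first two groups. The second says that $m(x)^\top Lm(y)=F(x,y)$. By (11) and (13), the difference between the two sides of (12) is then orthogonal to $m(x)$ for every $x$. This difference is supported on the third group, and $\phi$ is a basis, so it vanishes. Thus (12) holds.

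As $\varepsilon\to0$,
$$L_{21}+L_{31}\to\frac{3\alpha\tau_0}{M_0}J=\frac{6F_0}{M_0^2}J.$$
It follows that each of $L_{32},L_{21},L_{31}$ tends to $(3F_0/M_0^2)J$. Fix $\varepsilon$ so small that all entries of $L$ below the diagonal are positive and $\|N\|<1$.

**Step 4: strictness.** Choose a rational $\eta>0$ smaller than $1$, than $c/p$, and than every entry of $L$ below the diagonal. Choose initial scores so that (10) holds in the first phase. It then holds in all phases.

Apply Lemma 8, with the old actions as one block and each $u_j$ as its own block. Conditions 1 and 2 follow from (10). The increments of $\ell_t$ are:

- at most $\|S\|+\eta$ on steps of old actions;
- at most $c\le\|S\|$ on the last step of $u_p$;
- at most $\eta$ on all other steps.

We check condition 3, using (14). An old action has nonpositive entries against the first two groups, and entries greater than $\alpha-1$ against the third. A new action $u_j$ has negative entries against later new actions. Against the old actions its entries are either all nonpositive or all equal to $\alpha$. Against earlier new actions its entries exceed $\eta$. So condition 3 holds.

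Discard the first phase. The remaining run is strict. Phase $q$ lasts $\Theta(q^d)$ steps, so it occurs at time $\Theta(q^{d+1})$. During it the height lies between $W(q-\sigma)$ and $W(q)$, and so is $\Theta(q^d)$. ∎

### 6.4 Starting from zero

Apply Lemmas 9 and 10 with $d=k-1$. Add a constant to the initial score vector $z$ so that all its entries are positive. As in [13], add one setup action $*$, listed first, with $S_{v*}=z(v)=-S_{*v}$. Let $A$ be the resulting matrix. Its size is
$$(4d-5)+3(d+1)+1=7k-8.$$

Let both players play $*$ in round $0$. Since $A$ is skew-symmetric, they maximize the same score vector as long as their counts agree. After round $0$ this vector equals $z$ on the other actions and $0$ on $*$. From then on the score of $*$ only decreases, while the height stays positive.

Both players therefore follow the strict run of Lemma 10, with unique best responses. Finally,
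$$\mathrm{gap}_t=2H_t/t=\Theta(t^{-1/k}).\qquad∎$$
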